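\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pa}{\mathbb{P}}
\newcommand{\oF}{\overline{\mathbb{F}}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\Hh}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
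\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{punkt}[theorem]{$\!\!$}

\begin{document}
\title{A smooth proper rigid space over $\C_p$ need not have the homotopy type of a finite complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Finite complexes and varieties over $\oF_p$} \label{sec:1}

The \'etale invariants of a smooth proper variety over $\C$ are completions of the invariants of a finite CW complex. Over $k = \oF_p$ this breaks down, for a reason which goes back to Serre. Fix a supersingular elliptic curve $E$ over $k$. Then
\begin{punkt} \label{1.1} \quad
$D_p = \End (E) \otimes \Q$
\end{punkt}
\noindent is the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. It cannot act on a plane over $\Q_p$ or over $\R$. In particular $H^1 (E , \Q_\ell)$ has no rational structure which is respected by all endomorphisms.

Two recent papers turn this failure of functoriality into a property of a single variety. Esnault, Srinivas and Stix \cite{ESS} use a Schur index to construct smooth projective varieties over $k$ whose fundamental groups do not come from finitely generated discrete groups. Hu and Zhang \cite{HZ} construct a simply connected smooth projective variety whose $\ell$-adic cohomology ring is not defined over $\Q$. As they explain, this realizes an obstruction noticed by Sullivan. It also gives a negative answer, in characteristic $p$, to the question suggested by Grothendieck whether completed \'etale homotopy types of smooth proper varieties are those of finite complexes. In both papers the conclusion is that the variety does not lift to characteristic zero.

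The same question can be asked for rigid analytic spaces. In equal characteristic $p$ the examples above apply. Over $\C ((t))$, smooth rigid spaces do have a Betti homotopy type, by Achinger and Talpo \cite{AT}. This leaves the case of mixed characteristic, which we settle in this note. The answer is negative, although the ground field $\C_p$ is abstractly isomorphic to $\C$.

\section{Finite complexes and rigid spaces over $\C_p$} \label{sec:2}

Connected smooth proper rigid spaces $X$ over $\C_p$ are the $p$-adic counterparts of compact complex manifolds. If the analogy extended to their topology, they would have the following properties.

\begin{punkt} \label{2.1} \rm The \'etale fundamental group $\pi_1 (X)$ is the profinite completion of a finitely generated group. \end{punkt}
\begin{punkt} \label{2.2} \rm For every prime $\ell$, the $\ell$-completion of the \'etale homotopy type of $X$ is the $\ell$-completion of a finite CW complex. \end{punkt}
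\noindent Completion at $\ell$ preserves the cohomology rings with coefficients in $\Z / \ell^n$. Hence \ref{2.2} would imply:
\begin{punkt} \label{2.3} \rm The graded ring $H^* (X , \Q_\ell)$ is the scalar extension of a graded $\Q$-algebra. \end{punkt}

All three properties hold if $X$ is algebraic. For general $X$ the known finiteness results point in the same direction. The groups $H^i (X , \Z / n)$ are finite, even if $p \mid n$ by Scholze \cite{Sch}. The group $\pi_1 (X)$ is expected to be topologically finitely generated, see the introduction of \cite{AHLS}, and \ref{2.1} would be the natural explanation. Non-algebraic spaces can violate Hodge symmetry \cite{P} and formality \cite{PZ}, but so can compact complex manifolds.

We will disprove \ref{2.3} in a strong form. Recall that a field is real if $-1$ is not a sum of squares in it. Let $\mathcal{A}$ be a finite dimensional graded algebra over a field $L$ of characteristic zero. We say that $\mathcal{A}$ has a {\it real form} if there are a real field $F$, an algebraically closed field $\Omega$ containing $L$ and $F$, and a graded $F$-algebra $\mathcal{A}_F$ with $\mathcal{A}_F \otimes_F \Omega \cong \mathcal{A} \otimes_L \Omega$. A form over $\Q$ is a real form. Any two extensions of $L$ embed into a third, so the existence of a real form is not affected by extending $L$.

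Set $W = W (k)$. By a {\it model} we mean a smooth proper formal scheme $\fX$ over $W$ whose special fibre $X_0$ is connected and projective. Its generic fibre over $\C_p$ is denoted by $X$, and similarly for other letters.

\begin{theorem} \label{t2.4}
Let $p$ be any prime number.

{\rm a)} There is a connected smooth proper rigid space of dimension $3$ over $\C_p$ whose \'etale fundamental group is not the profinite completion of a finitely generated group.

{\rm b)} There is a model $\fX$ such that neither $\pi_1 (X)$ nor $\pi_1 (X_0)$ is the profinite completion of a finitely generated group.

{\rm c)} There is a model $\fX$ such that $H^*_{\dR} (X / \C_p)$ has no real form and $H^* (X , \Q_\ell)$ has no real form for any prime $\ell$, including $\ell = p$. Hence \ref{2.2} fails for every $\ell$. One can arrange that $X$ has dimension $5$, or alternatively that $X_0$ is simply connected.
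\end{theorem}

The proofs are given in sections \ref{sec:3} and \ref{sec:4}. We use the following standard facts about models.

\begin{punkt} \label{2.5} \rm
There are functorial isomorphisms of graded rings
\begin{align*}
H^* (X , \Z_\ell) & \cong H^* (X_0 , \Z_\ell) \quad \text{for} \; \ell \neq p \; , \\
H^*_{\dR} (X / \C_p) & \cong H^*_{\cris} (X_0 / W) \otimes_W \C_p \; , \\
H^* (X , \Q_p) \otimes_{\Q_p} B_{\dR} & \cong H^*_{\cris} (X_0 / W) \otimes_W B_{\dR} \; .
\end{align*}
See \cite[Corollary 5.4]{B2}, \cite[\S\,7]{BO} and \cite[Corollary 1.8]{Sch}.
\end{punkt}

Thus all the cohomology rings in c) can be computed on the special fibre. If no coefficients are shown, $H^* (X_0)$ will denote $\ell$-adic cohomology for some $\ell \neq p$ or crystalline cohomology, with scalars extended to an algebraically closed field $\Omega$ of characteristic zero. Tate twists are trivialized.

\begin{punkt} \label{2.6} \rm
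The blow-up of a model along a smooth closed formal subscheme of positive codimension is a model. So is the quotient by a finite group acting freely, and the quotient by a group of prime order $\neq p$ whose fixed locus is a divisor. These operations are carried out modulo each power of $p$, and they commute with reduction.
\end{punkt}

The argument of section \ref{sec:1} cannot be applied as it stands. The algebra $D_p$ is ramified at $p$, whereas $X$ has a cohomology with coefficients in $\Q_p$. We need a quaternion algebra which is ramified at real places only. Such algebras exist over real quadratic fields, and their action can be lifted.

\begin{prop} \label{p2.7}
Let $K$ be a totally real field of degree $e$ containing a quadratic field in which $p$ is inert. Then $D = D_p \otimes K$ is ramified exactly at the real places of $K$. For every order $R \subset D$ there is a formal abelian scheme $\fB$ of relative dimension $e$ over $W$ with an action of $R$. As a $D$-module,
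\[
H^1 (B_0) = \bigoplus_{\tau : K \to \Omega} V_\tau \; ,
\]
where $V_\tau$ is the simple module of dimension $2$ over $D \otimes_{K , \tau} \Omega$.
\end{prop}

\begin{proof}
By assumption $K_p = K \otimes \Q_p = \prod_{v \mid p} K_v$ contains the unramified quadratic extension $\Q_{p^2}$ of $\Q_p$. This field splits $D_p$. The first assertion follows, and we may identify $D \otimes \Q_p$ with $M_2 (K_p)$.

The $p$-divisible group $H = E [p^\infty]$ has dimension $1$ and height $2$, and $\End (H)$ is the maximal order of $D_p \otimes \Q_p$. Fix an embedding $\Z_{p^2} \subset \End (H)$. By Lubin--Tate theory, $H$ lifts together with this action to a $p$-divisible group $\tilde{H}$ over $W$, see \cite[Proposition 2.1]{G}. Choose a lattice $L \subset K_p^2$ which is stable under $R$ and $\Z_{p^2}$. It is free of rank $e$ over $\Z_{p^2}$, and $R$ acts on $L \otimes_{\Z_{p^2}} \tilde{H} \cong \tilde{H}^e$.

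On the other hand, the regular representation of $K$ embeds $D$ into $D_p \otimes M_e (\Q) = \End (E^e) \otimes \Q$. There is an abelian variety $A$ which is $D$-equivariantly isogenous to $E^e$ and on which $R$ acts. Namely, a multiple of the multiplication map is a homomorphism $R \otimes_{\Z} E^e \to E^e$, and we divide $R \otimes_{\Z} E^e$ by the largest abelian subvariety of its kernel.

Now compare $A [p^\infty]$ with $L \otimes_{\Z_{p^2}} H$. In both cases the part belonging to $K_v$ is isogenous to $H^{n_v}$, where $n_v = [K_v : \Q_p]$. By the Skolem--Noether theorem, any two embeddings of $M_2 (K_v)$ into the central simple $\Q_p$-algebra $\End (H^{n_v}) \otimes \Q$ are conjugate. Hence there is an $R$-equivariant isogeny $\varphi : A [p^\infty] \to L \otimes_{\Z_{p^2}} H$. The ring $R$ acts on $B_0 = A / \ker \varphi$, and $B_0 [p^\infty] \cong L \otimes_{\Z_{p^2}} H$ equivariantly.

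By the Serre--Tate theorem \cite[Theorem 1.2.1]{K}, lifting an abelian variety and its endomorphisms to $W / p^n$ is equivalent to lifting its $p$-divisible group and the induced endomorphisms. So $L \otimes_{\Z_{p^2}} \tilde{H}$ defines $\fB$. The last assertion holds because $H^1 (B_0) \cong H^1 (E) \otimes_{\Q} K$.
\end{proof}

Formal lifts with an action of a {\it commutative} algebra which is impossible on complex abelian varieties appear in \cite[Example 4.1.2]{CCO}. They are the basis of Petrov's examples \cite{P}. Their first cohomology, as a module over that algebra, still has a rational structure. This is no longer so for $D$.

\begin{lemma} \label{l2.8}
If $F \subset \Omega$ is a real field, then $H^1 (B_0)$ has no $D$-stable $F$-structure.
\end{lemma}

\begin{proof}
Replace $F$ by a real closure inside $\Omega$. All embeddings $\tau$ of $K$ then have values in $F$, and $D \otimes_{K , \tau} F$ is the division algebra of Hamilton quaternions over $F$. The $\tau$-eigenspace of a $D$-stable $F$-structure would be a module over this algebra of dimension $2$ over $F$. This is impossible.
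\end{proof}

In particular, there is no functorial real structure on the first cohomology of smooth proper rigid spaces over $\C_p$. It remains to make the action of $D$ visible in the topology of a single space. We fix the following data.

\begin{punkt} \label{2.9} \rm
By Dirichlet's theorem there is a prime $r \equiv 5 \bmod 8$ such that $p$ is inert in $K = \Q (\sqrt{r})$. The prime $2$ is inert as well. Hence $D = D_p \otimes K$ has the same ramification as the Hamilton quaternions over $K$, and we identify the two algebras. Let $R$ be the order generated by the integers of $K$ and the usual elements $i , j$. Let $\fB$ be the formal abelian surface given by Proposition \ref{p2.7}. Finally let $\varepsilon \in K$ be a unit of infinite order and norm $1$.
\end{punkt}

\section{Fundamental groups over $\C_p$} \label{sec:3}

We will play off an odd dimension against a quaternionic structure. This parity argument of Frobenius--Schur type is used in \cite[Theorem 2.13]{D} to exclude real cohomology theories for number rings, and in its Schur index form in \cite{ESS}. We need a version for representations with infinite image.

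\begin{lemma} \label{l3.1}
Let $\Delta$ be a finitely generated group with profinite completion $\pi$.

{\rm 1)} Let $M$ be a continuous finite dimensional representation of $\pi$ over a finite extension of $\Q_\ell$. Then restriction is an isomorphism from the continuous cohomology $H^1 (\pi , M)$ to $H^1 (\Delta , M)$.

{\rm 2)} Let $M$ be a finite dimensional complex representation of $\Delta$ with an equivariant antilinear map $J$ such that $J^2 = -1$. Then $\dim_{\C} H^1 (\Delta , M)$ is even.
\end{lemma}

\begin{proof}
A cocycle on $\Delta$ has values in any $\pi$-stable lattice $M_0$ containing its values on a set of generators. It defines a homomorphism from $\Delta$ to the profinite group $M_0 \rtimes \pi$, and this extends uniquely to $\pi$. This proves 1). In 2) the map $J$ makes $H^1 (\Delta , M)$ a vector space over the quaternions.
\end{proof}

Note also that $\dim H^1 (\Delta , M)$ does not change under extension of the field of coefficients.

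The threefold in a) will be a bundle with fibre $B$ over a Mumford curve. Let $\Lambda \subset \mathrm{PGL}_2 (\C_p)$ be a Schottky group which is free of rank $3$, and let $\tilde{C} \subset \Pa^1$ be its domain of discontinuity. Then $C = \tilde{C} / \Lambda$ is the analytification of a smooth projective curve of genus $3$. The $\Lambda$-torsor $\tilde{C} \to C$ is trivial on the members of a finite affinoid covering, see \cite[\S\,5.4]{FP}. Sending free generators to $i , j , \varepsilon$ gives a surjection
\[
\Lambda \longrightarrow Q_8 \times \varepsilon^{\Z} \subset R^\times \; ,
\]
where $Q_8$ is the quaternion group. Thus $\Lambda$ acts on $B$, and we set
\begin{punkt} \label{3.2} \quad
$X = (B \times \tilde{C}) / \Lambda$.
\end{punkt}
\noindent The map $f : X \to C$ is locally a product with fibre $B$, and the origin of $B$ gives a section. So $X$ is a connected smooth proper threefold, and $\pi_1 (X) \to \pi_1 (C)$ is surjective.

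The finite quotients of $\Lambda$ give connected finite \'etale covers of $C$. We obtain a surjection $\pi_1 (C) \to Q_8 \times \hat{\Z}$. Let $\rho$ be the irreducible representation of $Q_8$ of dimension $2$, and let $\eta$ run over the four characters of $Q_8$. For $\ell \neq p$ choose an embedding $K \subset \oQ_\ell$. Let $\chi$ be the $\ell$-adic character of $\hat{\Z}$ with $\chi (1) = \varepsilon$. We view $\rho$, $\eta$ and $\chi$ as representations of $\pi_1 (C)$ and of $\pi_1 (X)$.

\begin{lemma} \label{l3.3}
Let $\ell \neq p$. Then $\dim H^1 (\pi_1 (X) , \Q_\ell) = 6$. For a continuous character $\psi : \pi_1 (C) \to \oQ_\ell^\times$ we have
\[
\dim H^1 (\pi_1 (X) , \rho \otimes \psi) =
\begin{cases}
9 & \text{if $\psi$ is one of the characters $\eta \chi^{\pm 1}$,} \\
8 & \text{otherwise.}
\end{cases}
\]
\end{lemma}

\begin{proof}
By base change \cite[Theorem 7.7.1]{B1}, the sheaf $R^1 f_* \Z / \ell^n$ is the local system attached to the $\Lambda$-module $H^1 (B , \Z / \ell^n)$. The conjugates of $\varepsilon$ are $\varepsilon$ and $\varepsilon^{-1}$. So by \ref{2.5} and Proposition \ref{p2.7},
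\[
\Hh := R^1 f_* \oQ_\ell \cong (\rho \otimes \chi) \oplus (\rho \otimes \chi^{-1}) \; .
\]
Since $f$ has a section, the Leray spectral sequence gives an exact sequence
\[
0 \longrightarrow H^1 (C , M) \longrightarrow H^1 (X , f^* M) \longrightarrow H^0 (C , M \otimes \Hh) \longrightarrow 0
\]
for every $\ell$-adic local system $M$ on $C$. Here one first works with finite coefficients, where all groups are finite, and then passes to the limit. The middle term is $H^1 (\pi_1 (X) , M)$, and the outer terms can be computed on the algebraic curve.

For trivial $M$ of rank one the outer terms have dimensions $6$ and $0$. The local system $M = \rho \otimes \psi$ is irreducible of rank $2$. Hence $H^0 (C , M)$ and $H^2 (C , M)$ vanish, and $\dim H^1 (C , M) = 2 (2 \cdot 3 - 2) = 8$. Finally $\rho \otimes \rho = \bigoplus_\eta \eta$, so $M \otimes \Hh$ is the sum of the characters $\psi \eta \chi^{\pm 1}$. These eight characters are distinct because $\chi$ has infinite order.
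\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.4} a)]
Assume that $\pi_1 (X)$ is the profinite completion of a finitely generated group $\Delta$. Let $A$ be the abelianization of $\Delta$ modulo torsion. By Lemmas \ref{l3.1} and \ref{l3.3} we have $A \cong \Z^6$. The surjection $\pi_1 (X) \to \pi_1 (C)^{\mathrm{ab}} \cong \hat{\Z}^6$ factors through $\hat{A} \cong \hat{\Z}^6$, and therefore $\hat{A} = \pi_1 (C)^{\mathrm{ab}}$. So the continuous characters $\pi_1 (C) \to \oQ_\ell^\times$ are the same as the homomorphisms $A \to \oQ_\ell^\times$ whose values are $\ell$-adic units.

Realize $\rho$ over $\oQ$. In the torus $\Hom (A , \mathbb{G}_m)$ over $\oQ$ consider the jump locus
\[
S = \{ \psi \mid \dim H^1 (\Delta , \rho \otimes \psi) \ge 9 \} \; .
\]
The map $\Delta \to Q_8$ is onto, so $\rho \otimes \psi$ has no invariants and the coboundaries always have dimension $2$. A cocycle is given by its values on finitely many generators, subject to linear equations with coefficients in $\oQ [A]$. Hence $S$ is defined by the vanishing of minors and is Zariski closed. By Lemmas \ref{l3.1} and \ref{l3.3} it contains the $\oQ_\ell$-valued point $\chi$. By the Nullstellensatz it therefore contains a point $\psi : A \to \oQ^\times$. Let $L$ be the number field generated by the values of $\psi$.

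For almost all primes $\ell$ and every embedding $\iota : \oQ \to \oQ_\ell$, the values of $\iota \psi$ are units. Moreover $\iota \rho \cong \rho$. So Lemmas \ref{l3.1} and \ref{l3.3} apply to $\iota \psi$. They show that $\iota \psi$ is one of the characters $\eta \chi^{\pm 1}$ and that
\[
\dim H^1 (\Delta , \rho \otimes \psi) = 9 \; .
\]
If $\ell$ splits in $K$, the characters $\eta \chi^{\pm 1}$ have values in $\Z_\ell^\times$, and hence $\iota (L) \subset \Q_\ell$ for every $\iota$. Thus almost all primes which split in $K$ split completely in $L$. By Chebotarev's theorem $L \subset K$.

Now embed $\oQ$ into $\C$. The character $\psi$ is real valued, so the quaternionic structure of $\rho$ is also one for $\rho \otimes \psi$. By Lemma \ref{l3.1} the dimension of $H^1 (\Delta , \rho \otimes \psi)$ is even. This is a contradiction.
\end{proof}

To obtain good reduction we use finite monodromy, at the cost of a larger fibre. Dividing a product by a finite group in this way is a device of Serre \cite{S}, which is also used in \cite{ESS} and \cite{P}.

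\begin{proof}[Proof of Theorem \ref{t2.4} b)]
Let $r$ be as in \ref{2.9}, let $\zeta$ be a primitive $r$-th root of unity, and set $K' = \Q (\zeta + \zeta^{-1})$. This field has even degree $(r-1)/2$ and contains $\Q (\sqrt{r})$. Consider the quaternion algebra
\[
D' = \Q (\zeta) \oplus \Q (\zeta) u \quad \text{with} \; u^2 = -1 \; \text{and} \; u \zeta u^{-1} = \zeta^{-1}
\]
over $K'$. It is ramified at all real places. It is split at the finite places not above $r$, because there $\Q (\zeta) / K'$ is unramified and $-1$ is a unit. By reciprocity it is also split at the unique place above $r$. Hence $D' \cong D_p \otimes K'$.

The elements $\zeta$ and $u$ generate a group $G$ of order $4r$, which spans an order of $D'$. Let $\fB'$ be the formal abelian scheme attached to this order by Proposition \ref{p2.7}. Since $G$ spans $D'$, the $V_\tau$ are pairwise non-isomorphic irreducible representations of $G$. Realized over $\oQ$ and viewed over $\C$ they are quaternionic, because $D'$ is definite. In particular they are self-dual. Let $\sigma$ be one of them, taken with coefficients in $\oQ_\ell$ for some $\ell \neq p$.

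By \cite[Proposition 15]{S} there is a smooth projective connected curve $C_0$ over $k$ on which $G$ acts freely. Lift the curve $C_0 / G$ to $W$. The \'etale covering lifts uniquely, so we get a model $\fC$ with a free action of $G$. Set $\fX = (\fB' \times \fC) / G$. Using \ref{2.5} and the K\"unneth formula we find
\[
H^1 (\pi_1 (X) , \sigma) \cong H^1 (\pi_1 (X_0) , \sigma) \cong (H^1 (B'_0) \otimes \sigma)^G \oplus H^1 (C_0 / G , \sigma) \; .
\]
The first summand has dimension $1$. The second has dimension $2 (2g - 2)$, where $g$ is the genus of $C_0 / G$. The sum is odd, and Lemma \ref{l3.1} gives the assertion.
\end{proof}

This model has relative dimension $(r+1)/2$. For $p \equiv \pm 2 \bmod 5$ we may take $r = 5$, which gives a threefold with good reduction.

\section{Cohomology rings over $\C_p$} \label{sec:4}

Voisin \cite{V} showed that endomorphisms of a torus can be recorded in a cohomology ring by blowing up their graphs. Proposition \ref{p4.1} uses the version of this construction in \cite[\S\,2]{HZ}, with $\fB$ in place of a supersingular elliptic curve. We include the argument because we need it for all real fields and for crystalline cohomology.

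Given a form $\mathcal{A}_F$ of an $\Omega$-algebra $\mathcal{A}$, the group $\Aut (\Omega / F)$ acts on $\mathcal{A}$ by semilinear ring automorphisms, and its fixed field in $\Omega$ is $F$. A subspace which is stable under this group is defined over $F$. Hence it will be enough to describe the relevant subspaces in terms of the multiplication alone.

We keep the notation of \ref{2.9}. The elements $a = i$ and $b = \varepsilon j$ generate $D$ as a $\Q$-algebra, since $b^2 = - \varepsilon^2$ generates $K$. In $\fM = \fB \times \fB$ consider
\[
\fM_1 = \fB \times 0 \; , \quad \fM_2 = 0 \times \fB \; ,
\]
and the graphs $\fM_3 , \fM_4 , \fM_5$ of $1 , a , b$. Choose $15$ points of $\Pa^1 (W)$ with distinct reductions, and divide them into sets $I_1 , \ldots , I_5$ with $|I_\nu| = \nu$. Let $\fT \subset \fM \times \Pa^1$ be the disjoint union of the $\fM_\nu \times \{ t \}$ for $t \in I_\nu$. The blow-up $\fZ$ of $\fM \times \Pa^1$ along $\fT$ is a model of relative dimension $5$.

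\begin{prop} \label{p4.1}
The truncated ring $H^* (Z_0) / H^{\ge 4} (Z_0)$ has no real form.
\end{prop}

\begin{proof}
Assume that it has a form over a real field $F \subset \Omega$. Put $V = H^1 (B_0)$ and $U = H^1 (Z_0) = V \oplus V$. Let $U_\nu \subset U$ be the kernel of the restriction to the special fibre of $\fM_\nu$. Then $U_1 = 0 \oplus V$ and $U_2 = V \oplus 0$, and the graph of an endomorphism $\varphi$ gives the subspace $\{ (- \varphi^* v , v) \}$. Since $D$ is a division algebra, the $U_\nu$ have pairwise intersection zero.

Let $\bar{H}^2$ and $\bar{H}^3$ be the quotients of $H^2 (Z_0)$ and $H^3 (Z_0)$ by the products of classes of degree one. Write $h$ for the class of a point on $\Pa^1$ and $e_t$ for the exceptional classes. The blow-up formula gives
\[
\bar{H}^2 = \Omega h \oplus \bigoplus_t \Omega e_t \quad \text{and} \quad \bar{H}^3 = h U \oplus \bigoplus_{\nu} \bigoplus_{t \in I_\nu} e_t (U / U_\nu) \; ,
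\]
with the evident multiplication $\bar{H}^2 \times U \to \bar{H}^3$. Let $N_\nu \subset \bar{H}^2$ be spanned by the $e_t$ with $t \in I_\nu$. Multiplication by $x \in \bar{H}^2$ is injective on $U$ unless $x$ lies in one of the $N_\nu$. For $0 \neq x \in N_\nu$ its kernel is $U_\nu$.

It follows that $\Aut (\Omega / F)$ preserves the union of the $N_\nu$. It permutes the maximal linear subspaces of this union, which are the $N_\nu$ themselves. They have different dimensions, so each $N_\nu$ is stable, and then so is each $U_\nu$. Hence all the $U_\nu$ are defined over $F$.

Therefore $U_3 , U_4 , U_5$ are the graphs of maps $f_3 , f_4 , f_5 : U_1 \to U_2$ which are defined over $F$. On $U_1 = V$ we have $f_3^{-1} f_4 = a^*$ and $f_3^{-1} f_5 = b^*$. So $V$ has a $D$-stable $F$-structure, contrary to Lemma \ref{l2.8}.
\end{proof}

In \cite{HZ} the fundamental group is removed by blowing up the example inside a projective space. This is not available here, because $\fZ$ is not algebraizable. We use a Kummer construction instead.

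\begin{lemma} \label{l4.2}
The formal scheme $\fM$ has a closed embedding into a model $\fY'$ with simply connected special fibre.
\end{lemma}

\begin{proof}
For odd $p$ put $m = 2$, let $\fE$ be an elliptic curve over $W$, and let $g = -1$ on $\fA = \fM \times \fE$. For $p = 2$ put $m = 3$, let $\fE$ be the curve $y^2 + y = x^3$ with its automorphism $\omega$ of order $3$, and define
\[
g (x_1 , x_2 , t) = (- x_2 , x_1 - x_2 , \omega t) \quad \text{on} \; \fA = \fM \times \fM \times \fE \; .
\]
In both cases $g - 1$ divides $m$. It is therefore an \'etale isogeny, and the fixed locus of $g$ is a finite set of sections. Blow them up. For $m = 2$ the fixed locus becomes a divisor.

For $m = 3$, each exceptional divisor contains two fixed components. They are the projectivized eigenspaces of $g$ on the tangent space, with eigenvalues $\lambda$ the two primitive cube roots of unity. On the normal bundle of such a component, $g$ has the eigenvalue $\lambda$ transversally to the divisor and $\lambda^2 / \lambda = \lambda$ along it. So it acts as a scalar, and after blowing up these components the fixed locus is a divisor.

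Let $\tilde{\fA}$ be the resulting model and set $\fY' = \tilde{\fA} / \langle g \rangle$. Choose $t \in \fE (W)$ whose reduction is not fixed by $g$. Then $\fM \times \{ t \}$, respectively $\fM \times \{ 0 \} \times \{ t \}$, is disjoint from its translates under $g$. Hence it embeds into $\fY'$.

Let $Y''$ be a connected Galois \'etale cover of $Y'_0$. Its pullback to $\tilde{A}_0$ comes from an \'etale cover of $A_0$, by birational invariance of $\pi_1$. By the Serre--Lang theorem, $k (Y'') \subset k (A')$ for an \'etale isogeny $A' \to A_0$. We may assume that $g$ lifts to $A'$, by taking $A' = A_0 / A_0 [n]^0$ for suitable $n$. The Galois group of $k (A') / k (Y'_0)$ is generated by the maps $x \mapsto gx + s$ with $s$ in the kernel of the isogeny. Each of them has a fixed point on $A'$, because $g - 1$ is surjective. Above every fixed point of $g$ on $A_0$ there is one on $\tilde{A}_0$. So each generator has a fixed point on $A' \times_{A_0} \tilde{A}_0$. It therefore lies in an inertia group and acts trivially on $Y''$. Thus $Y'' = Y'_0$.
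\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.4} c)]
By \ref{2.5} and Proposition \ref{p4.1}, the model $\fZ$ is an example of dimension $5$.

For the simply connected example, let $\fY$ be the blow-up of $\fY' \times \Pa^1$ along $\fT$. It contains $\fZ$ as the strict transform of $\fM \times \Pa^1$. The Betti number $\beta = b_2 (Y_0) \ge 1$ is the same for all our cohomology theories by \cite{KM}. Put $N = \beta + 5$ and $\fP = \fY \times (\Pa^1)^N$. Let $\fX$ be the blow-up of $\fP$ along $\fZ \subset \fY \times \{ 0 \}$. Then $X_0$ is simply connected. We show that a real form of $H^* (X_0)$ would give one of $H^* (Z_0) / H^{\ge 4} (Z_0)$. The recovery of the centre from the exceptional summands follows \cite[\S\,3]{HZ}, where it is traced back to Schreieder.

Let $\xi$ be the exceptional class, and let $h_1 , \ldots , h_N$ be the classes coming from the factors $\Pa^1$. The centre has codimension at least $N$. So in degrees $n \le 7$ the blow-up formula reads
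\[
H^n (X_0) = H^n (P_0) \oplus \bigoplus_{m \ge 1} \xi^m H^{n - 2m} (Z_0) \; ,
\]
with the products $y \cdot \xi^m z = \xi^m (y |_{Z_0} \, z)$ and $\xi^m z \cdot \xi^{m'} z' = \xi^{m + m'} (z z')$.

For $x \in H^2 (X_0)$ let $\Ann (x)$ be its annihilator in $H^2 (X_0)$. We claim that
\[
\Omega \xi = \{ x \in H^2 (X_0) \mid \dim \Ann (x) \ge N \} \; .
\]
Clearly $\xi$ is killed by all the $h_\mu$. Now let $x = y + c \xi$ with $0 \neq y \in H^2 (P_0)$. If $y' + c' \xi$ kills $x$, then $y y' = 0$. Write $y = y_0 + \sum c_\mu h_\mu$ with $y_0 \in H^2 (Y_0)$, and similarly for $y'$. Then
\[
c_\mu y'_0 + c'_\mu y_0 = 0 \quad \text{for all} \; \mu \; , \qquad c_\mu c'_\nu + c_\nu c'_\mu = 0 \quad \text{for} \; \mu \neq \nu \; .
\]
If $y_0 \neq 0$, then $y'$ is determined by $y'_0$. If $y_0 = 0$, some $c_\mu$ is non-zero and $y'$ is determined by $c'_\mu$. In both cases $\dim \Ann (x) \le \beta + 1 < N$. This proves the claim.

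Assume that $H^* (X_0)$ has a form over a real field $F$. By the claim, some non-zero multiple $\xi'$ of $\xi$ is defined over $F$. Hence so are the spaces
\[
\Ann (\xi) = \{ y \in H^2 (P_0) \mid y |_{Z_0} = 0 \} \quad \text{and} \quad J^n = \{ w \in H^n (X_0) \mid \Ann (\xi) \, w = 0 \} \; .
\]
A class of degree less than $2N$ on $P_0$ which is killed by all the $h_\mu$ is zero. Therefore
\[
J^n = \bigoplus_{m \ge 1} \xi^m H^{n - 2m} (Z_0) \quad \text{for} \; n \le 5 \; .
\]
So for $n \le 3$ the map $z \mapsto \xi' z$ identifies $H^n (Z_0)$ with $J^{n+2} / \xi' J^n$, which is defined over $F$. For $w \in J^{n+2}$ and $w' \in J^{n'+2}$ with $n + n' \le 3$ there is a unique $w'' \in J^{n + n' + 2}$ with $w w' = \xi' w''$. The class of $w''$ is the product in $H^* (Z_0)$ of the classes of $w$ and $w'$. Thus the product is defined over $F$ as well. This contradicts Proposition \ref{p4.1}.
\end{proof}

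The theorem also says something about the lifting problem. The special fibres in b) and c) carry the obstructions of \cite{ESS} and \cite{HZ}, respectively. So they do not lift to smooth proper schemes in characteristic zero. Nevertheless they lift compatibly to all the rings $W / p^n$. Hence these topological obstructions concern algebraic lifts only, and do not obstruct formal ones.

Two questions remain. Smooth proper rigid curves are algebraic, so by a) the least dimension in which \ref{2.1} fails is $2$ or $3$. We do not know whether \ref{2.1} and \ref{2.2} hold for all surfaces. Secondly, the quaternion algebras used above are split at every finite place, and so they become split over $K (\sqrt{-1})$. Our arguments therefore do not exclude forms over $\Q (\sqrt{-1})$. It would be interesting to know whether the cohomology ring of every smooth proper rigid space over $\C_p$ is defined over this field.

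\end{document}
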